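\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\DD{\mathbb D}
\def\A{\mathcal A}
\def\E{\mathcal E}
\def\Nc{\mathcal N}
\def\R{\mathcal R}
\def\Zc{\mathcal Z}
\def\1{\mathbf 1}
\def\<{\langle}
\def\>{\rangle}
\def\tb{\bar\theta}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spm}{Spm}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\WD}{WD}

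\begin{document}

\title{Root numbers of $2$-adic hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the local root number of every hyperelliptic curve over a finite extension of $\Q_2$, with no restriction on the genus or on the ramification. After an explicit tame base change, whose effect is read off from conductor exponents, the root number is the product of three Hilbert symbols and a sign. All of these are computed from a Weierstrass equation by a local $2$-descent.
\end{abstract}

\maketitle

\section*{Introduction}

The parity conjecture predicts that an abelian variety over a number field has odd rank precisely when the product of its local root numbers is $-1$. Over a $p$-adic field $K$, the root number $w(A/K)=\pm1$ is the sign of the $\epsilon$-factor of the Weil--Deligne representation $\WD(A)$. This definition goes through Brauer induction and does not say how to obtain the sign from equations.

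For elliptic curves the problem was solved by Rohrlich \cite{Roh} for $p\geq5$, by Kobayashi \cite{Kob} for $p=3$, and by T.~and V.~Dokchitser \cite{DD1,DD2} for $p=2$. In higher dimension, semistable and tame reduction are treated in \cite{BKS} and \cite{Bis1}. In the wild case, Melninkas \cite{Mel} gave a formula for curves of genus $2$ with $p=5$ and maximal inertia image, and Bisatt \cite{Bis2} gave a similar one for certain curves $y^2=f(x)$ with $\deg f=p$ odd.

This paper is about $p=2$. Here wild ramification occurs in every genus and is not detected by the splitting field of $f$. For curves of genus $2$ with a suitable Richelot isogeny, V.~Dokchitser and Maistret \cite{DM} conjectured a formula involving that isogeny. At $p=2$ they proved it for good ordinary reduction, and Gehrunger \cite{Geh} recently proved it for semistable curves. Outside special families, we know of no formula for wildly ramified $2$-adic curves of genus at least $2$.

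\subsection{The main setup and results}\label{setup}
Let $K/\Q_2$ be finite, and let $C/K$ be the curve $y^2=f(x)$, where $f$ is separable of degree $2g+2\geq4$ with leading coefficient $c$. Every hyperelliptic curve has such an equation. Let $J$ be the Jacobian and put $w(C/K):=w(J/K)$. Consider the condition
\begin{itemize}
\item[$(*)$] the Galois group of $f$ and the image of inertia in $\WD(J)$ are $2$-groups.
\end{itemize}
It places no restriction on wild inertia.

Let $L=K[x]/(f)$ and let $\theta$ be the class of $x$. Under $(*)$ there is a Galois-stable partition of the roots into pairs, because the number of partitions into pairs is odd. We fix one. It defines an involution $\theta\mapsto\tb$ of $L$, whose fixed algebra $M$ has degree $g+1$. Put
\[P(x)=(x-\theta)(x-\tb)\in M[x],\qquad h=f'(\theta)/(\theta-\tb)\in L^\times .\]
Let $M_2$ be the \'etale algebra whose geometric points are the unordered pairs $\{i,j\}$ of distinct geometric points of $M$. Let $R,\delta_M\in M_2^\times$ have the values $\Res(P_i,P_j)$ and $(\mu_i-\mu_j)^2$, where $\mu$ is any generator of $M$.

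Finally, let $\Lambda\subset L^\times/L^{\times2}$ be the group generated by the norms $\Nm_{L\otimes K'/L}(x-\theta)$, where $K'/K$ is finite, $x\in K'$ and $f(x)\in K'^{\times2}$. Let $r$ be the $\F_2$-dimension of $\Nm_{L/M}(\Lambda)\subset M^\times/M^{\times2}$. Let $s$ be the number of field factors of $M$, increased by one if $c\in K^{\times2}$.

\begin{thm}\label{main}
Let $C$ be a hyperelliptic curve over a finite extension $K$ of $\Q_2$.
\begin{enumerate}
\item Suppose that $(*)$ holds. There exists $a\in\Lambda$ with $a/h\in M^\times L^{\times2}$, and for any such $a$,
\[w(C/K)=(-1)^{r+s}\cdot(c\disc M,-1)_K\cdot(R,-\delta_M)_{M_2}\cdot\bigl(h,\,ac(\tb-\theta)\bigr)_L .\]
\item In general, write the least common multiple of the odd positive integers up to $3g$ as a product of primes $\ell_1\cdots\ell_k$. Put $K_0=K$ and $K_i=K(\varpi_K^{1/\ell_1\cdots\ell_i})$. Then $(*)$ holds over an unramified extension $K'/K_k$ of odd degree, and
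\[w(C/K)=w(C/K')\cdot\prod_{i=1}^k\Bigl(\frac{q_K}{\ell_i}\Bigr)^{(n_i-n_{i-1})/(\ell_i-1)},\]
where $n_i$ is the conductor exponent of $J$ over $K_i$.
\end{enumerate}
\end{thm}

\begin{rem}
The proof shows that $\dim\Lambda=\frac12\dim L^\times/L^{\times2}$. So $\Lambda$ is found as in an ordinary $2$-descent \cite{Sch}, by searching for points until this dimension is reached. In (2), a shorter tower may be used whenever it gives $(*)$. Theorem~\ref{odd} is a version of (1) for equations of odd degree.

The theorem concerns residue characteristic $2$ only, so it complements the formula of \cite{Mel} and does not contain it. We do not know whether the condition on inertia can be dropped from (1).
\end{rem}

\begin{rem}
The proof compares $C$ with a totally degenerate curve having the same $2$-torsion. The idea that root numbers should be compared through the relative position of Kummer images goes back to Kramer--Tunnell \cite{KT} and Mazur--Rubin \cite{MR}. See Morgan \cite{Mor} for hyperelliptic curves, and Poonen--Rains \cite{PR} for the quadratic forms involved. The use of Kato's $\epsilon$-isomorphism to tell Lagrangians in Galois cohomology apart is due, in rank two, to Burungale--Kobayashi--Nakamura--Ota \cite{BKNO}. We construct what we need of such an isomorphism in higher rank. In rank one it is, up to normalization, that of Kato and Nakamura \cite{Nak2}. The $2$-isogeny formula for elliptic curves \cite{DD2} is an input to our proof.
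\end{rem}

\subsection{Structure of the paper}
In Section~\ref{S1} we orient the Galois cohomology of symplectic representations. This yields a sign $\eta(A)$ which depends only on $\WD(A)$. In Section~\ref{S2} we compare $\eta(A)w(A/K)$ for abelian varieties with the same $2$-torsion, and in Section~\ref{S3} we make the comparison explicit for hyperelliptic curves. In Section~\ref{S4} we show that $\eta(A)=1$ when inertia acts through a $2$-group, and we deduce Theorem~\ref{main}.

\section*{Notation and conventions}

Throughout, $K/\Q_2$ has degree $d$, uniformizer $\varpi_K$, residue field of order $q_K$ and absolute Galois group $G_K$. The $2$-adic cyclotomic character is $\chi$. For an \'etale $K$-algebra $L$, the symbol $(\cdot,\cdot)_L$ is the product of the quadratic Hilbert symbols of its factors, and $L_2$, $\delta_L$ are defined as in \ref{setup}. The coefficient field $E/\Q_2$ is finite and is enlarged when needed. For subspaces $U,U'$ of the same dimension we put $[U,U']=(-1)^{\dim U/(U\cap U')}$.

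We identify $(\varphi,N,G_K)$-modules with Weil--Deligne representations, and we attach $\WD(A)$ to the Tate module $V_\ell A$. It is independent of $\ell$, including $\ell=2$ (see \cite{Noo}). Let $\St$ be the representation of a split Tate curve. By uniformization,
\[\WD(A)\simeq\WD(B)\oplus(\rho\otimes\St),\]
where $B$ has potentially good reduction and $\rho$ is a rational Artin representation \cite{Sab}. We recall that $w(\rho\otimes\St)=(-1)^{\<\1,\rho\>}\det\rho(-1)$ for orthogonal $\rho$ \cite{Roh}, and that a \emph{hyperbolic} representation $\Pi'\oplus\Pi'^*(1)$ has root number $\det\Pi'(-1)$.

\section{Root numbers and orientations of Galois cohomology}\label{S1}

\subsection{Orientations}
Let $H$ be a nondegenerate quadratic space of dimension $2m$ in characteristic $0$. An \emph{orientation} is an element of $\det H$ of Gram determinant $(-1)^m$. Let $U\subset H$ be a Lagrangian with basis $(e_i)$, and choose $f_j$ with $(e_i,f_j)=\delta_{ij}$. Then $o(U)=e_1\wedge f_1\wedge\dots\wedge e_m\wedge f_m$ is an orientation depending only on $U$, and $o(U')=[U,U']\,o(U)$.

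\subsection{$(\varphi,\Gamma)$-modules}
Let $\R_\A$ be the Robba ring of $\Q_2$ in the variable $X$, with coefficients in a reduced affinoid algebra $\A$. Let $\gamma,\sigma\in\Gamma$ satisfy $\chi(\gamma)=\exp4$ and $\chi(\sigma)=-1$. Let $D$ be a $(\varphi,\Gamma)$-module of rank $m$ over $\R_\A$, and put $D^\vee=D^*(1)$. We use the following results of \cite{KPX}.
\begin{itemize}
\item $R\Gamma(D)$ is computed by the Koszul complex of $\psi-1$ and $\gamma-1$ on $D^\sigma$, and $D/(\psi-1)$ is finite over $\A$.
\item $R\Gamma(D)$ is perfect of Euler characteristic $-m$, commutes with base change, and is Tate dual to $R\Gamma(D^\vee)$. For a family of Galois representations it is the Galois cohomology.
\item $\det D=\R_\A(\delta_D)\otimes\mathcal L_D$ for a character $\delta_D$ of $\Q_2^\times$ and a line bundle $\mathcal L_D$ on $\Spm\A$.
\end{itemize}
Put $\lambda(D)=\det R\Gamma(D)^{-1}$. We call $D$ \emph{symplectic} if it is given a perfect alternating pairing into $\R_\A(1)$. If moreover $H^0$ vanishes on all fibres, then $H^1(D)$ is a vector bundle with a perfect symmetric form.

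\begin{prop}\label{orient}
To each symplectic $D$ over $\R_E$ with $H^0(D)=0$ one can attach an orientation $o(D)$ of $H^1(D)$ with the following properties.
\begin{enumerate}
\item It is compatible with isomorphisms and orthogonal sums, and it varies analytically in families.
\item If $D'\subset D$ is a Lagrangian $(\varphi,\Gamma)$-submodule and $H^0(D/D')=0$, then $o(D)=\delta_{D'}(-1)\,o(H^1(D'))$.
\end{enumerate}
\end{prop}

We first construct an isomorphism $\epsilon_D:\mathcal L_D\to\lambda(D)$ for every $D$. Working locally on $\A$, fix a generator $e$ of $\mathcal L_D$.

\subsection{The module $D^{\psi=0}$}\label{psi}
For an interval $I\subset(0,1)$ close to $1$, let $\R_I$ and $D_I$ denote sections over $\{|X|\in I\}$. For $n\geq0$ put
\[j_n(x)=(1+\sigma)\bigl((1+X)\varphi^{n+2}x\bigr),\qquad G_n=(1+X)^{(\chi(\gamma)^{2^n}-1)/2^{n+2}}\,\gamma^{2^n}.\]
The decomposition of $D$ into the pieces $(1+X)^a\varphi^{n+2}(D)$ gives
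\begin{equation}\label{dec}
(D^{\psi=0})^\sigma=\bigoplus_{0\leq a<2^n}\gamma^aj_n(D),\qquad\gamma^{2^n}j_n=j_nG_n .
\end{equation}

Fix $I=[\varrho,\varrho^{1/2}]$ with $\varrho\in2^\Q$. On the Banach module $D_I$ we have $\gamma^{2^n}\to1$ in operator norm, hence $G_n\to1+X$. For large $n$ we may therefore let $u\in\R_I$ act as $u(G_n-1)$. This defines a second $\R_I$-module structure $D_I^{(n)}$, and $\|u(G_n-1)-u(X)\|\leq c_n\|u\|$ with $c_n\to0$.

Since $D_I$ is projective, there are $x_i\in D_I$ and linear forms $l_i$ with $x=\sum l_i(x)x_i$. Evaluating the same sum in $D_I^{(n)}$ gives an $\R_I$-linear map $\iota_n:D_I\to D_I^{(n)}$. It tends to the identity, so it is bijective for large $n$. Any two sequences of linear maps $D_I\to D_I^{(n)}$ tending to the identity differ by automorphisms tending to $1$.

Let $Z$ act as $\gamma-1$, and put $I_n=I^{1/2^n}$. By \eqref{dec}, $j_0(D_{I_n})$ is the module of sections of a vector bundle on $\Spm\A\times\{|Z|\in I_n\}$, namely the pullback of $D_I^{(n)}$ along $X=(1+Z)^{2^n}-1$. The same construction applies on the boundary circles. These bundles thus glue to a bundle $\Nc$ of rank $m$ near $|Z|=1$, with global sections $(D_{[b,1)}^{\psi=0})^\sigma$ for some $b$ (compare \cite[Thm.~3.1.1]{KPX}). Over $I_n$, the line bundle $\det\Nc$ is generated by the pullback of
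\[s_n=\delta_D(2)^{-n-2}\,(\det\iota_n)(e).\]

On the circle common to $I_n$ and $I_{n+1}$ we have
\begin{equation}\label{cauchy}
\|s_{n+1}/s_n-1\|\longrightarrow0 .
\end{equation}
Indeed, $j_{n+1}=j_n\varphi$ and $\varphi G_{n+1}=G_n^2\varphi$. So $\iota_{n+1}$ induces the linear isomorphism
\[\varphi^*D_{\{\varrho\}}\to D^{(n)}_{\{\varrho^{1/2}\}},\qquad1\otimes x+(1+X)\otimes x'\mapsto\varphi\iota_{n+1}x+G_n\varphi\iota_{n+1}x' .\]
This tends to the Frobenius isomorphism $1\otimes\varphi$, so it differs from $\iota_n\circ(1\otimes\varphi)$ by automorphisms tending to $1$. Finally $\varphi e=\delta_D(2)e$.

\begin{lem}\label{bdry}
Let $\DD$ be the family over $\Spm\A\times\{|Z|<1\}$ obtained from $D$ by multiplying the action of $\gamma$ by $(1+Z)^{-1}$. For $|Z|$ close enough to $1$, its cohomology lies in degree $1$, and $1-\varphi\psi$ induces an isomorphism $H^1(\DD)\simeq\Nc$.
\end{lem}

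\begin{proof}
As $\psi$ is locally nilpotent on $D/D_{[b,1)}$, we may compute cohomology with $D_{[b,1)}$. Applying $1-\varphi\psi$ to the component $x$ of a cocycle $(x',x)$, where $(\gamma-1)x'=(\psi-1)x$ in $\DD$, defines the map. It suffices to check the assertions at each point, with a uniform bound on $|Z|$. Let $u$ be the value of $1+Z$ at the point, and write $D$ for the fibre.

Put $J_0=[b^2,b]$ and $J_k=J_0^{1/2^k}$. Some $\gamma^{2^n}-1$ has norm less than $\frac12$ on $D_{J_0}$ and on $D_{\{b\}}$, uniformly over $\A$. So $\gamma-u$ is invertible on both once $|u-1|$ is close to $1$. Since $D^{\psi=1}\subset D_{[b^2,1)}$, we get $H^0=0$. The same argument for $D^\vee$ gives $H^2=0$. Hence $\gamma-u$ is bijective on the finite-dimensional space $D^\sigma/(\psi-1)$, and $H^1=(D^{\psi=1})^\sigma/(\gamma-u)$ has dimension $m$.

It remains to prove injectivity. Suppose that $\psi x=x$ and that the section $(1-\varphi)x$ of $\Nc$ vanishes at $u$. Then $(1-\varphi)x=(\gamma-u)y$ with $y\in(D_{[b,1)}^{\psi=0})^\sigma$. Put $x_0=(\gamma-u)^{-1}x\in D_{J_0}$ and $x_{k+1}=\varphi x_k+y\in D_{J_{k+1}}$. By induction $(\gamma-u)x_k=x$. Thus $x_0$ and $x_1$ agree on their common circle, and applying $\varphi$ shows the same for $x_k$ and $x_{k+1}$. The $x_k$ glue to an element $\tilde x\in D^\sigma$ with $\tilde x=\varphi\tilde x+y$. So $\psi\tilde x=\tilde x$ and $x=(\gamma-u)\tilde x$.
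\end{proof}

\subsection{The isomorphism $\epsilon_D$}
Take $n$ large and $\varrho'\in I_n\cap2^\Q$. Using Lemma~\ref{bdry} and $s_n$, glue $\lambda(\DD)$ on $\{|Z|\leq\varrho'\}$ to the trivial bundle on $\{|Z|\geq\varrho'\}\cup\{\infty\}$. The result is a line bundle on $\mathbb P^1_\A$, so locally on $\A$ it is some $\mathcal O(k)$. Hence $\lambda(\DD)$ has a unique generator $v_n$ on the inner disc such that $Z^{-k}v_n/s_n$ extends to a unit on the outer disc with value $1$ at $\infty$. It does not depend on $\varrho'$.

A function close to $1$ on a circle is a product of units on the two discs, both equally close to $1$. So \eqref{cauchy} gives $v_{n+1}(0)/v_n(0)\to1$, and we define
\[\epsilon_D(e)=\lim_nv_n(0)\in\lambda(D).\]
For the same reason the limit does not depend on the $\iota_n$ or on $\varrho$. By construction, $\epsilon_D$ is compatible with isomorphisms, base change and direct sums.

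\begin{lem}\label{dual}
Let $e'$ be the generator of $\mathcal L_{D^\vee}$ dual to $e$. Tate duality pairs $\epsilon_D(e)$ and $\epsilon_{D^\vee}(e')$ to $c(m)\delta_D(-1)$, where $c(m)\neq0$ depends only on the rank $m$.
\end{lem}

\begin{proof}
Let $F(D)$ be the value of the pairing multiplied by $\delta_D(-1)$. It is an analytic unit in families. It does not change when $D$ is replaced by the graded module of a filtration by saturated $(\varphi,\Gamma)$-submodules. Indeed, the two lie in a family over the affine line, on which every unit is constant.

Let $D=\R_Ee$ have rank one, with $\delta_D(2)\notin2^\Z$. It is well known (see \cite{Nak2}) that $\psi-1$ is then surjective and that $1-\varphi$ maps $D^{\psi=1}$ isomorphically onto $(\R_E^+)^{\psi=0}e$. The latter is free on $(1+X)e$ over the distribution algebra of $\Gamma$. We may take $\iota_n(e)=e$, so that all $s_n$ equal $y=(1+\sigma)((1+X)e)$. Hence $\epsilon_D(e)$ is the class of the element $x\in D^{\psi=1}$ with $(1-\varphi)x=y$. Define $x',y'$ likewise for $D^\vee$.

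Let $\{u,v\}=\operatorname{res}(\<u,v\>\,dX/(1+X))$. In Herr's complex, $x$ corresponds to the cocycle $(-(\gamma-1)^{-1}y,x)$. The image of $\varphi$ is orthogonal to the kernel of $\psi$, so the cup product of $x$ and $x'$ is a universal nonzero multiple of $\{(\gamma-1)^{-1}y,y'\}$. Write $(\gamma-1)^{-1}=\sum_{a<2^n}\gamma^a(\gamma^{2^n}-1)^{-1}$ and use \eqref{dec}. Only $a=0$ contributes, and we get
\[\{(\gamma-1)^{-1}y,y'\}=2\{(G_n-1)^{-1}e,\sigma e'\}\longrightarrow2\{X^{-1}e,\sigma e'\}=-2\delta_D(-1).\]

So $F$ is a constant $c(m)$ on sums of $m$ such modules. By Zariski density the same holds for all sums of modules of rank one, hence for all trianguline modules, and in particular for crystalline representations. By \cite[Thm.~1.1]{BIP}, a rigid function on the generic fibre of a framed local deformation ring is zero if it vanishes at the crystalline points. Thus $F=c(m)$ on all \'etale $D$.

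By the slope filtration theorem \cite{Ked}, any $D$ has a graded module $\bigoplus D_i\otimes\nu_i$ with $D_i$ \'etale and $\nu_i$ unramified. As a function of the $\nu_i(2)\in\mathbb G_m$, the value $F$ equals $c(m)$ when all $|\nu_i(2)|=1$. It therefore does so everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{orient}]
Let $D$ be symplectic of rank $2m$. Then $\delta_D=\chi^m$, and the Pfaffian gives a generator $e$ of $\mathcal L_D$. By Lemma~\ref{dual}, the Gram determinant of $\epsilon_D(e)$ depends only on $m$. For $D=D'\oplus D'^\vee$, the same lemma gives
\[\epsilon_D(e)=\pm c(m)\,\delta_{D'}(-1)\,o(H^1(D')),\]
with a sign depending only on $m$. Define $o(D)=\epsilon_D(e)/(\pm c(m))$ for all $D$. This is an orientation, and it satisfies (2) for split $D$. The general case of (2) follows by scaling the extension class to zero. Compatibility with orthogonal sums holds up to a constant depending only on the ranks, and this constant is $1$ by (2).
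\end{proof}

\subsection{The sign $\eta$}
Let $\Pi$ be a $(\varphi,N,G_K)$-module of rank $2g$ with a perfect alternating pairing into $\1(1)$, and suppose that $\Hom(\1,\Pi)=0$. These conditions hold for $\WD(A)$. The pairing is unique up to isomorphism after enlarging $E$.

Let $\Fil$ be a Lagrangian $K\otimes E$-submodule of $\Pi_{\rm dR}$, placed in degree $0$ of a filtration with jumps $-1$ and $0$. Berger's functor \cite{Ber} gives a symplectic $(\varphi,\Gamma_K)$-module $D$. Explicitly, let $D_0(\Pi)$ be the module attached to the trivial filtration, and let $t=\log(1+X)$. Then $D$ lies between $tD_0(\Pi)$ and $D_0(\Pi)$, and it is cut out by $\Fil$ along the zeros of $t$.

We have $H^0(D_0(\Pi))=\Hom(\1,\Pi)=0$. So $H^0(D)=0$, and the Bloch--Kato exponential
\[\Pi_{\rm dR}/\Fil=H^0(D_0(\Pi)/D)\longrightarrow H^1(D)\]
is injective. Its image $H^1_e$ is isotropic \cite{Nak1} of dimension $dg$, hence Lagrangian. For $D$ attached to $V_2A$ it is the span of the Kummer image of $A(K)$. By Shapiro's lemma we may define
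\[\eta(\Pi)=\bigl((-1)^d\det(\Ind_K^{\Q_2}\1)(-1)\bigr)^g\cdot w(\Pi)\cdot\frac{o(\Ind_K^{\Q_2}D)}{o(H^1_e)}\in\{\pm1\},\]
and we put $\eta(A)=\eta(\WD(A))$.

\begin{prop}\label{eta}
The sign $\eta(\Pi)$ does not depend on $\Fil$. It is multiplicative in direct sums and invariant under induction. It equals $1$ if $\Pi$ is hyperbolic, and also if $\Pi=\rho\otimes\St$ with $\rho$ an orthogonal Artin representation without invariants.
\end{prop}

\begin{proof}
The choices of $\Fil$ form a product of Lagrangian Grassmannians, which is connected. Modifying $D_0(\Pi)$ by the universal Lagrangian gives a family of symplectic modules over it, in which the $H^1_e$ form a subbundle. So $\eta$ is constant by Proposition~\ref{orient}(1), which also gives multiplicativity.

In both of the last two cases, $\Pi$ has a Lagrangian subobject $\Pi'$ with $\Hom(\1,\Pi/\Pi')=0$ and $w(\Pi)=\det\Pi'(-1)$. Choose $\Fil$ complementary to $\Pi'_{\rm dR}$. Then $D'=tD_0(\Pi')$ is Lagrangian in $D$ with quotient $D_0(\Pi/\Pi')$, and $H^1_e=H^1(D')$. Moreover
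\[\delta_{\Ind D'}(-1)=\det\Pi'(-1)\cdot(-1)^{dg}\cdot\det(\Ind\1)(-1)^g .\]
So $\eta(\Pi)=1$ by Proposition~\ref{orient}(2).

Induction along a finite extension of $K$ preserves the ratio of orientations, and it multiplies $w$ by a sign depending only on the extension and on $g$. It therefore multiplies $\eta$ by such a sign, which is $1$ by the hyperbolic case.
\end{proof}

\section{Abelian varieties with the same $2$-torsion}\label{S2}

\subsection{The Demushkin relation}
Let $G$ be the maximal pro-$2$ quotient of $G_K$. By the classification of Demushkin, Serre and Labute \cite{Lab}, $G$ is the quotient of a free pro-$2$ group $F$ of rank $d+2$ by one relator $\omega=\omega_1\cdots\omega_l$. Each $\omega_i$ has the form $x^2$ or $x^ky^{-1}xy$ with $k\in\Z_2^\times$, and each generator occurs in exactly one $\omega_i$. For pro-$2$ modules over $G$, the cohomology of $G$ is that of $G_K$.

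The map $H^1(K,\Z_2(1))\to H^1(K,\F_2)$ is onto. By Nakayama's lemma, every cocycle $F\to\Z_2(1)$ therefore factors through $G$. So every such cocycle vanishes on $\omega$, and hence on each $\omega_i$. It follows that $\chi(\omega_i)=1$, and that $\chi(x)=1$ when $\omega_i=x^ky^{-1}xy$.

\subsection{A form on cocycles}\label{form}
The following is a variant of Turaev's intersection form for surfaces with boundary \cite{Tur}. Fix a symplectic representation $\bar\rho$ of $G$ on $V=\F_2^{2g}$. Its lifts to representations $\rho:F\to\GSp_{2g}$ with multiplier $\chi$ are parametrized by a power series ring $R_F$ over $\Z_2$. Let $T$ be the module of such a lift, and let $\Zc=Z^1(F,T)$. We identify $\Zc$ with $T^{d+2}$ by evaluating at the generators, which gives it a standard basis.

For $\xi,\xi'\in\Zc$, write $\xi\cup\xi'=\partial z$ with $z$ a $1$-cochain on $F$, and put $B(\xi,\xi')=z(\omega)$. This does not depend on $z$. For $v\in T$, the cochain $\sigma\mapsto\<v,\xi'(\sigma)\>$ has coboundary $\partial v\cup\xi'$. The cochain $\sigma\mapsto\<\xi(\sigma),\xi'(\sigma)\>$ has coboundary $\xi'\cup\xi-\xi\cup\xi'$. Hence
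\begin{equation}\label{B}
B(\partial v,\xi')=\<v,\xi'(\omega)\>,\qquad B(\xi',\xi)-B(\xi,\xi')=\<\xi(\omega),\xi'(\omega)\>.
\end{equation}
Choose a matrix $\beta$ over $\Z_2$ with $\<\beta u,v\>-\<\beta v,u\>=\<u,v\>$. Then
\[S(\xi,\xi')=B(\xi,\xi')+\<\beta\xi(\omega),\xi'(\omega)\>\]
is symmetric. If $\rho(\omega)=1$, then $Z^1(G,T)=(\partial T)^\perp$, and $S$ induces the cup product on $H^1(K,T)$ up to a fixed unit.

\begin{lem}\label{det}
Over $R_F$ we have $\det S=c_0\Phi^2\det\bigl(1+\beta(\rho(\omega)-1)\bigr)$, with $c_0\in\Z_2^\times$ and $\Phi\in R_F^\times$.
\end{lem}

\begin{proof}
By \eqref{B}, $S(\xi,\xi')=B(\xi+\partial(\beta\xi(\omega)),\xi')$. Since $(\partial v)(\omega)=(\rho(\omega)-1)v$, this gives $\det S=\det B\cdot\det(1+\beta(\rho(\omega)-1))$. The matrix of $B$ is block triangular, and its diagonal blocks are the analogous forms $B_i$ for the words $\omega_i$. For $\omega_i=x^2$ we have $B_i(\xi,\xi')=-\<\xi(x),x\xi'(x)\>$, whose determinant is a constant unit.

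Let $\omega_i=x^ky^{-1}xy$, and put $N_k=(x^k-1)/(x-1)$ and $l(\xi')=\xi'(x)+(x-1)\xi'(y)$. The cocycle rules give
\[\xi'(\omega_i)=N_k\xi'(x)+x^ky^{-1}l(\xi'),\qquad B_i(\xi,\xi')=\chi(y)^{-1}\<\xi(y),l(\xi')\>\quad\text{if }\xi(x)=0.\]
Over the fraction field of $R_F$, decompose the first argument of $B_i$ as a coboundary plus a cocycle vanishing at $x$. This change of basis has determinant $\det(x-1)\neq0$. The map $\xi'\mapsto(\xi'(\omega_i),l(\xi'))$ has determinant $\det N_k\det(x-1)$. By \eqref{B}, $\det B_i$ is thus a constant unit times $\det N_k$.

As $k$ is odd, $N_k$ is invertible and $x^{(1-k)/2}N_k$ is invariant under $x\mapsto x^{-1}$. Since $x$ acts symplectically, the form $\<u,x^{(1-k)/2}N_kv\>$ is alternating. So $\det N_k$ is the square of a Pfaffian.
\end{proof}

For an orientation $o$ of a quadratic space with a given basis, define $\Delta(o)$ by requiring $\Delta(o)\,o$ to be the wedge of the basis. Then $\Delta(o)^2$ is the signed Gram determinant. For a Lagrangian $N$ we write $\Delta(N)=\Delta(o(N))$.

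\begin{lem}\label{Delta}
Let $A/K$ be principally polarized, and suppose that the representation $\rho_A$ on $T_2A$, in a symplectic basis, lifts $\bar\rho$. Let $N_A\subset\Zc$ consist of the cocycles of $G$ whose class comes from $\varprojlim A(K)/2^n$. Then
\[\Delta(N_A)=c_1\,\eta(A)\,w(A/K)\,\Phi(\rho_A),\]
with $c_1$ independent of $A$.
\end{lem}

\begin{proof}
The derived group of $\GSp_{2g}$ is simply connected. By Pa\v sk\=unas--Quast \cite[Introduction]{PQ}, the framed deformation ring of $\bar\rho:G_K\to\GSp_{2g}$ with fixed multiplier $\chi$ is therefore a normal domain. So its rigid generic fibre is normal and connected, and the Zariski open subspace where $H^0=0$ is connected.

On this subspace, taking preimages of Lagrangians matches the orientations of $H^1$ analytically with those of $\Zc$. Proposition~\ref{orient} thus gives an analytic function $\Delta(o)$. By Lemma~\ref{det}, $\Delta(o)/\Phi$ has constant square, so it is constant. It remains to apply the definition of $\eta$.
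\end{proof}

\begin{lem}\label{lin}
Let $S_0$ and $S_1=S_0+2S'$ be even unimodular forms on $\Z_2^{2m}$, with Lagrangian summands $N_0$ and $N_1$. Put $q_i(x)=\frac12S_i(x,x)\bmod2$. Define $h\in\F_2^{2m}$ by $S'(x,x)\equiv S_0(h,x)$, and put $\tau_h(x)=x+S_0(h,x)h$. Then $q_0(h)=0$ and
\[\Delta(N_1)/\Delta(N_0)\equiv[\bar N_1,\tau_h\bar N_0]\cdot\bigl(1+\tr(S_0^{-1}S')\bigr)\pmod4 .\]
\end{lem}

\begin{proof}
The Arf invariants of $q_0$ and $q_1=q_0+S_0(h,\cdot)$ differ by $q_0(h)$, and both vanish. So $q_0(h)=0$.

Lift $h$ to $\Z_2^{2m}$, and lift $\tau_h$ by the same formula. Then $\det\tau_h\equiv1\bmod4$, and $\tau_h^*S_0=S_0+2S''$ with $S''=(1+\frac12S_0(h,h))\,S_0(h,\cdot)^{\otimes2}$. The form $S'-S''$ is even, and $\tr(S_0^{-1}S'')\equiv0\bmod4$. The trace of the product of a symmetric matrix and an even one is even. So replacing $(S_0,N_0)$ by $(\tau_h^*S_0,\tau_h^{-1}N_0)$ changes neither side modulo $4$, and we may assume $h=0$.

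Now $S'=C+C^t$ for some integral matrix $C$. By successive approximation there is $\phi\equiv1+2S_0^{-1}C\bmod4$ with $\phi^*S_0=S_1$. Hence $\Delta(N_1)=\det\phi\cdot[\phi N_1,N_0]\,\Delta(N_0)$, where the bracket is computed over $\Q_2$. We have $\det\phi\equiv1+\tr(S_0^{-1}S')\bmod4$. The two families of Lagrangians of a split even unimodular lattice remain disjoint modulo $2$, so the bracket equals $[\bar N_1,\bar N_0]$.
\end{proof}

\subsection{A central extension}\label{central}
Suppose that $\bar\rho$ preserves a quadratic form $Q$ on $V$ with polarization $\<\cdot,\cdot\>$. Choose $\beta$ so that $\<\beta v,v\>\equiv Q(v)$. The Lie algebra $\mathfrak{sp}(V)$ is spanned by the maps $n_e=\<e,\cdot\>e$ with $e\in V$, and $\tr(\beta n_e)=Q(e)$. So the functional $\tr(\beta\,\cdot)$ is Galois invariant.

The kernel of $\Sp_{2g}(\F_2[t]/t^3)\to\Sp(V)$ is a central extension of $\mathfrak{sp}(V)$ by itself. Its pushout along this functional is an equivariant central extension $\mathcal S$ of $\mathfrak{sp}(V)$ by $\{\pm1\}$. Let
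\[\kappa:H^1(K,\mathfrak{sp}(V))\to H^2(K,\{\pm1\})=\{\pm1\}\]
be the connecting map.

\begin{prop}\label{cong}
In the setting of \ref{central}, let $A_0,A_1$ be as in Lemma~\ref{Delta}, with Kummer images $\Lambda_0,\Lambda_1\subset H^1(K,V)$. Write $\rho_{A_1}\equiv(1+2X)\rho_{A_0}\bmod4$, with $X$ a cocycle in $\mathfrak{sp}(V)$. Define a cocycle $h$ in $V$ by $\<v,X(\sigma)v\>=\<h(\sigma),v\>$, and put $\tau_h(x)=x+(h\cup x)h$. Then
\[\eta(A_0)w(A_0/K)\cdot\eta(A_1)w(A_1/K)=\kappa(X)\cdot[\Lambda_1,\tau_h\Lambda_0].\]
Moreover, the cup product has a quadratic refinement $q_1$ which vanishes on $h$ and on $\Lambda_1$, and which equals $h\cup\cdot$ on $\Lambda_0$.
\end{prop}

\begin{proof}
Since $R_F$ is a power series ring, there is a lift $\rho_t$ of $\bar\rho$ to $F$ over $\Z_2[[t]]$ which equals $\rho_{A_0}$ at $t=0$ and $\rho_{A_1}$ at $t=2$. Modulo $(2,t^2)$ it is $(1+tX)\bar\rho$. We have $\rho_t(\omega)=1+t(t-2)Y(t)$ for some matrix $Y$. Reducing modulo $(2,t^3)$ shows that $\kappa(X)=(-1)^{\tr\beta Y(0)}$.

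We compute $S(\xi,\xi)$ modulo $(2,t^2)$. Over this ring $Q(\rho_t(\sigma)v)=Q(v)+t\<h(\sigma),\sigma v\>^2$, and therefore
\[\partial(Q\circ\xi)=\xi\cup\xi+t\,(h\cup\xi)^2,\]
the square being taken pointwise. Thus $B(\xi,\xi)=Q(\xi(\omega))+tB(h,\xi)^2$. As $h(\omega)=0$, this says that $S(\xi,\xi)=tS(h,\xi)^2$. So the forms $S_0$ and $S_1$, obtained at $t=0$ and $t=2$, are even, and $h$ is the vector of Lemma~\ref{lin}.

The module $N_{A_i}$ is a Lagrangian summand, because the Kummer image is saturated in $H^1(K,T_2A_i)$. Its reduction is the preimage of $\Lambda_i$ in $Z^1(G,V)$. The form $q_1$ of Lemma~\ref{lin} therefore descends to $H^1(K,V)$ and has the stated properties.

Let a dot denote the derivative at $t=0$. We have $S'\equiv\dot S\bmod2$, and $S_0^{-1}$ is even. So Lemma~\ref{det} gives, modulo $4$,
\[1+\tr(S_0^{-1}S')\equiv1+\tr(S_0^{-1}\dot S)=1+2\frac{\dot\Phi}{\Phi}-2\tr\beta Y(0)\equiv\kappa(X)\frac{\Phi(\rho_{A_1})}{\Phi(\rho_{A_0})}.\]
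By Lemmas~\ref{Delta} and \ref{lin}, the two sides of the asserted formula are congruent modulo $4$. Both are signs, so they are equal.
\end{proof}

\section{Hyperelliptic curves and $2$-descent}\label{S3}

\subsection{Equations of odd degree}\label{odddeg}
In this section $L$ is an \'etale algebra of degree $2g+1$ whose Galois group is a $2$-group. A generator $\theta$ of $L$, with characteristic polynomial $f$, defines a curve $y^2=f(x)$.

The $2$-torsion $V$ of its Jacobian is the module of even sets of geometric points of $L$. The Weil pairing counts intersections, and it has the invariant refinement $Q(e)=|e|/2$. We identify $H^1(K,V)$ with the kernel of the norm $L^\times/L^{\times2}\to K^\times/K^{\times2}$. The cup product is then $(\cdot,\cdot)_L$, and the Kummer map is induced by $x-\theta$ \cite{Sch}.

\begin{prop}\label{compare}
Let $\theta_0,\theta_1$ generate $L$, with polynomials $f_i$, Jacobians $J_i$ and Kummer images $\Lambda_i$. Put $d_i=f_i'(\theta_i)$ and $h=d_1/d_0$. Let $u\in L_2^\times$ have the values $(\theta_{1,\alpha}-\theta_{1,\alpha'})/(\theta_{0,\alpha}-\theta_{0,\alpha'})$. Then
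\[\eta(J_0)w(J_0/K)\cdot\eta(J_1)w(J_1/K)=(-d_1,d_0)_L\cdot(u,-\delta_L)_{L_2}\cdot[\Lambda_1,\tau_h\Lambda_0].\]
\end{prop}

\begin{proof}
Let $\theta_1$ vary in the variety of generators of $L$, which is geometrically a configuration space. Its geometric fundamental group is generated by loops around the diagonals, indexed by the pairs $e=\{\alpha,\alpha'\}$. Such a loop acts on the Tate module as the square of the transvection in a vanishing cycle reducing to $e$ \cite{AC}. Modulo $4$ it acts as $1+2n_e$.

So the geometric monodromy modulo $4$ factors through $\bigoplus_e\F_2$. This is the group of the torsor of square roots of $u$, which is trivial at $\theta_0$. Hence in Proposition~\ref{cong} we may take $X=\sum u_en_e$, where $(u_e)$ is a Kummer cocycle of $u$. The cocycle $h$ there is $\sum u_ee$, whose class is $d_1/d_0$.

It remains to compute $\kappa(X)$. The pullback of $\mathcal S$ to $\bigoplus_e\F_2$ is generated by $-1$ and the lifts $z_e=1+tn_e$. These are involutions, permuted by Galois. From $[n_e,n_{e'}]=\<e,e'\>(n_{e+e'}+n_e+n_{e'})$ we get $z_ez_{e'}=(-1)^{\<e,e'\>}z_{e'}z_e$. We compare this with two other extensions.

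The first is the pullback of the extension of $V$ formed by the even products of Clifford generators $\gamma_\alpha$, where $\gamma_\alpha^2=1$. It is the restriction of the spin cover for the trace form of $L$. By Springer's formula (see \cite{Ser}), its connecting map gives the ratio of the Hasse invariants of $\Tr(hx^2)$ and $\Tr(x^2)$.

The second is the abelian extension generated by elements $y_{\alpha\alpha'}=-y_{\alpha'\alpha}$ of square $-1$. It is a pushout of the module induced from $\Z/4$ twisted by the character of $\sqrt{\delta_L}$. Its connecting map gives $(u,-\delta_L)_{L_2}$.

In the Baer sum of the two, the elements $\gamma_\alpha\gamma_{\alpha'}y_{\alpha\alpha'}$ depend only on $e$ and satisfy the relations of the $z_e$. So $\kappa(X)$ is the product of the two contributions.

Finally, let $W(a)$ be the Weil index of $\Tr_{L/K}(ax^2)$, so that $W(ab)W(1)=W(a)W(b)(a,b)_L$. The forms $\Tr(hx^2)$ and $\Tr(x^2)$ have the same discriminant, so the first contribution is $W(h)/W(1)$. By Euler's formulas, $\Tr(x^2/d_i)$ is the sum of $\<1\>$ and $g$ hyperbolic planes. Hence $W(d_0)=W(d_1)$, and $W(h)/W(1)=(h,d_0)_L=(-d_1,d_0)_L$.
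\end{proof}

\subsection{A totally degenerate curve}\label{deg}
Since a $2$-group acting on an odd number of points fixes one, we may write $L=K\times L'$. Fix a Galois-stable partition into pairs of the geometric points of $L'$, with fixed algebra $M$. Let $(\alpha_0,\theta)$ generate $L$, with polynomial $f$, curve $C$, Jacobian $J$ and Kummer image $\Lambda$.

Define $R\in M_2^\times$ as in \ref{setup}, and put
\[h=\bigl(f'(\alpha_0),\,f'(\theta)/(\theta-\tb)\bigr)\in L^\times .\]
Let $U\subset H^1(K,V)$ be the image of $1\times M^\times$. Let $s$ be the number of field factors of $M$, and let $r=\dim\Lambda/(\Lambda\cap U)$. Note that $U$ is the kernel of the map $H^1(K,V)\to M^\times/M^{\times2}$ given by $\Nm_{L'/M}$.

\begin{lem}\label{mumford}
Let $\mu\in M^{\times2}$ generate $M$, and put $\theta_0=(0,\mu+\varepsilon^2(\theta-\tb)/2)$. For small $\varepsilon\in K^\times$, the corresponding Jacobian $J_0$ satisfies $\WD(J_0)=\Ind_M^K\St$ and $\Lambda_0=U$.
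\end{lem}

\begin{proof}
The curve is $y^2=x\prod_iP_{0,i}(x)$, where $P_{0,i}\to(x-\mu_i)^2$ as $\varepsilon\to0$. Fix small radii $\varrho<\varrho'$ and then take $\varepsilon$ small. Outside the discs $|x-\mu_i|<\varrho$, each $P_{0,i}$ has an analytic square root close to $x-\mu_i$. On the disc $|x-\mu_i|\leq\varrho'$, the function $f_0/P_{0,i}$ has an analytic square root defined over $K(\mu_i)$, because $\mu$ is a square.

So the curve is obtained from the rational curve $y^2=x$ by removing $2g$ discs and attaching $g$ annuli $y^2=P_{0,i}(x)$, whose ends are defined over $K(\mu_i)$. It is geometrically a Mumford curve, and the homology of its skeleton is the permutation lattice $\mathcal X$ of $M$. This gives $\WD(J_0)$, as well as a uniformization $J_0=\mathbb T/\mathcal X$ with $\mathbb T=\Res_{M/K}\mathbb G_m$.

The double covers defined by the $\sqrt{P_{0,i}}$ split over each of the pieces above, so they are topological covers. Hence $\mathbb T[2]\subset V$ is spanned by the chosen pairs. As $H^1(K,\mathcal X)=0$, the group $\mathbb T(K)=M^\times$ maps onto $J_0(K)$. So $\Lambda_0=U$.
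\end{proof}

\begin{prop}\label{formula}
The set $\Lambda\cap hU$ is nonempty, and for any $a$ in it,
\[\eta(J)\eta(J_0)w(C/K)=(-1)^{r+s}(f'(\alpha_0)\disc M,-1)_K\,(R,-\delta_M)_{M_2}\,(h,\theta-\tb)_{L'}\,(a,h)_L .\]
\end{prop}

\begin{proof}
Apply Proposition~\ref{compare} with $\theta_1=(\alpha_0,\theta)$ and $\theta_0$ as in Lemma~\ref{mumford}. We have $w(J_0/K)=(-1)^s(\disc M,-1)_K$. Modulo squares, $d_0=(1,\theta-\tb)$. So the two meanings of $h$ agree, and $(-d_1,d_0)_L=(h,\theta-\tb)_{L'}$.

There are three kinds of pairs in $L_2$.
\begin{itemize}
\item On the chosen pairs, $u=\varepsilon^{-2}$ is a square.
\item On the pairs containing $\alpha_0$, the element $\delta_L$ is a square and $u\equiv\theta-\alpha_0$. They contribute $(f'(\alpha_0),-1)_K$.
\item The remaining pairs form an algebra of degree $4$ over $M_2$, in which $\delta_L\equiv\delta_M$. The norm of $u$ to $M_2$ tends to $R/\delta_M^2$. They contribute $(R,-\delta_M)_{M_2}$.
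\end{itemize}

It remains to show that $a$ exists and that $[\Lambda,\tau_hU]=(-1)^r(a,h)_L$. This is clear if $h\in U$. Otherwise write the group additively, put $U_0=U\cap h^\perp$, and take $v\in U\setminus U_0$. The form $q_1$ of Proposition~\ref{cong} vanishes on $U_0$. The plane $U_0^\perp/U_0$ has exactly two singular lines, spanned by $h$ and $h+v$, and $\tau_hU$ is the preimage of the second.

The image of $\Lambda\cap U_0^\perp$ is one of these lines. So $a$ exists and $\Lambda\cap U=\Lambda\cap U_0$. For the first line, $(a,h)_L=1$ and $\Lambda\cap\tau_hU=\Lambda\cap U$. For the second, $(a,h)_L=-1$ and $\Lambda\cap\tau_hU$ has one more dimension.
\end{proof}

\section{Computation of root numbers}\label{S4}

\begin{lem}\label{ell}
We have $\eta(\rho\otimes\St)=1$ for every orthogonal Artin representation $\rho$. We also have $\eta(\E)=1$ for every elliptic curve $\E/K$ with $j\neq1728$ and a rational point of order $2$.
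\end{lem}

\begin{proof}
Write $\E:y^2=x(x^2+a_2x+a_4)$, so that $a_2\neq0$, and put $D=a_2^2-4a_4$. Let $\phi$ be the isogeny with kernel generated by $(0,0)$. For an isogeny, let $\sigma$ denote $-1$ to the power $\operatorname{ord}_2(|\mathrm{coker}|/|\ker|)$, computed on $K$-points. The $2$-isogeny formula \cite[\S5]{DD2} states that
\[w(\E/K)=\sigma(\phi)\,(a_2,-a_4)_K\,(-2a_2,D)_K .\]

In Proposition~\ref{formula} we have $M=K$, $h=(a_4,\theta)$ and $(-1)^{r+s}=\sigma(\hat\phi)$. We may take for $a$ the Kummer class $(a_4,-\theta)$ of $(0,0)$. Then $(a,h)_L=(a_4,-1)_K$, and so
\[\eta(\E)\eta(\St)w(\E/K)=\sigma(\hat\phi)\,(\theta,\theta-\tb)_{L'} .\]
The reciprocity law for the symbol $\{(t-a_2)/2,\,t,\,t^2-D\}\in H^3(K(t),\F_2)$ gives $(\theta,\theta-\tb)_{L'}=(a_2,a_4)_K(-2a_2,-D)_K$. Also $\sigma(\phi)\sigma(\hat\phi)=(-1)^d=(-2,-1)_K$. Comparing the two formulas, we find $\eta(\E)=\eta(\St)$.

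Take for $\E$ a nontrivial quadratic twist of a Tate curve. Then $\eta(\E)=1$ by Proposition~\ref{eta}, so $\eta(\St)=1$. Both assertions follow, the first by Proposition~\ref{eta} again.
\end{proof}

\begin{prop}\label{one}
If inertia acts on $\WD(A)$ through a $2$-group, then $\eta(A)=1$.
\end{prop}

\begin{proof}
By Lemma~\ref{ell} we may assume that $A$ has potentially good reduction. If $K'/K$ is unramified of odd degree, then $\Ind_{K'}^K\WD(A_{K'})$ is the sum of $\WD(A)$ and a hyperbolic representation. So such a base change preserves $\eta$, and we may assume that $G_K$ acts on $A[3]$ through a $2$-group.

Fix a polarization, and choose a stable lattice $T\subset V_3A$ with $3T^\sharp\subset T\subset T^\sharp$, where $T^\sharp$ is the dual lattice. Then $A[3]\simeq T/3T^\sharp\oplus T^\sharp/T$ is symplectic with cyclotomic multiplier. The subgroup $\mathrm{SL}_2(\F_3)\wr S_g$ has odd index in $\Sp_{2g}(\F_3)$. So $G_K$ preserves a decomposition of $A[3]$ into orthogonal planes, and
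\[A[3]\simeq\bigoplus_i\Ind_{K_i}^KV_i,\]
where each $V_i$ has dimension $2$ and cyclotomic determinant.

Consider the modular curve over $K_i$ classifying elliptic curves with a point of order $2$ and a symplectic identification of their $3$-torsion with $V_i$. It has genus $0$ and its Hodge bundle has degree $3$, so it is a projective line. Hence $V_i\simeq\E_i[3]$ for some $\E_i/K_i$ as in Lemma~\ref{ell}. Put
\[W=\Bigl(V_3A\oplus\bigoplus_i\Ind_{K_i}^K(V_3\E_i)^{\rm ss}\Bigr)\otimes\overline\Q_3 .\]
This representation is semisimple and satisfies $W\simeq W^*(1)$. Inertia acts on it through a finite $2$-group, and every constituent of its reduction has even multiplicity.

Let $W_1\simeq W_1^*(1)$ be an irreducible constituent of $W$. Write $W_1=\Ind W_0$, the induction being from an unramified extension and $W_0$ being irreducible on inertia. As the inertia image has order prime to $3$, all constituents of $W$ have irreducible reduction. Those with the same reduction as $W_1$ have the form $\Ind(W_0\otimes\nu)$, for a unique unramified $\nu$ with trivial reduction. Duality sends $\nu$ to $\nu^{-1}$, and so it fixes only $\nu=1$. Hence $W_1$ has even multiplicity, and $W$ is hyperbolic.

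The summands of $W$ coming from potentially multiplicative $\E_i$ are hyperbolic, and we discard them. Proposition~\ref{eta} then gives $\eta(A)\prod\eta(\E_i)=1$, the product being over the remaining curves. We conclude by Lemma~\ref{ell}.
\end{proof}

\begin{thm}\label{odd}
In the setting of \ref{deg}, suppose that inertia acts on $\WD(J)$ through a $2$-group. Then for any $a\in\Lambda\cap hU$,
\[w(C/K)=(-1)^{r+s}(f'(\alpha_0)\disc M,-1)_K\,(R,-\delta_M)_{M_2}\,(h,\theta-\tb)_{L'}\,(a,h)_L .\]
\end{thm}

\begin{proof}
In Proposition~\ref{formula}, $\eta(J_0)=1$ by Lemma~\ref{ell} and $\eta(J)=1$ by Proposition~\ref{one}.
\end{proof}

\begin{lem}\label{tame}
Let $A/K$ be an abelian variety of dimension $g$, let $\ell$ be an odd prime, and put $K'=K(\varpi_K^{1/\ell})$. If $n$ and $n'$ are the conductor exponents of $A$ over $K$ and $K'$, then
\[w(A/K')=w(A/K)\Bigl(\frac{q_K}{\ell}\Bigr)^{(n'-n)/(\ell-1)}.\]
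\end{lem}

\begin{proof}
Put $\Pi=\WD(A)$ and write $\Ind_{K'}^K\1=\1\oplus\tau$. The character $\det\tau$ is tame of order at most $2$, hence unramified. So $w(A/K')=w(A/K)\,w(\Pi\otimes\tau)$.

On inertia, $\tau$ is the sum of the characters $\xi$ of order $\ell$. The inertia character of $\Pi$, and that of the kernel of its monodromy operator, are rational. So all the $\Pi\otimes\xi$ have the same conductor $n''$, and $(\ell-1)n''=n'-n+2g(\ell-1)$.

Let $k$ be the order of $q_K$ modulo $\ell$, so that $(\frac{q_K}{\ell})=(-1)^{(\ell-1)/k}$. Then $\tau$ is a sum of $(\ell-1)/k$ irreducible representations $\Ind\xi$, induced from the unramified extension $K_{(k)}$ of degree $k$. If $k$ is odd, none of them is self-dual, and $w(\Pi\otimes\tau)=1=(\frac{q_K}{\ell})$.

If $k$ is even, then $\Pi\otimes\xi$ is conjugate-symplectic for $K_{(k)}/K_{(k/2)}$. Its unramified quadratic twist is conjugate-orthogonal, so it has root number $1$ for additive characters trivial on $K_{(k/2)}$ \cite[Prop.~5.2]{GGP}. Such a character differs from one factoring through the trace by an element of trace zero, on which $\xi$ is trivial. Hence $w(\Pi\otimes\Ind\xi)=(-1)^{n''}$, and $w(\Pi\otimes\tau)=(\frac{q_K}{\ell})^{n''}$.
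\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We return to the notation of \ref{setup}.

(1) Let $\tilde C$ be the curve $y^2=(1-\varepsilon^2x)f(x)$, of genus $g+1$, with Jacobian $\tilde J$. Choose $\varrho$ with $|\alpha|<|4|\varrho$ for all roots $\alpha$ of $f$. Take $\varrho'$ much larger than $\varrho$, and $\varepsilon\in K^\times$ with $|\varepsilon^2|\varrho'<|4|$.

Over $|x|\leq\varrho'$ the curves $C$ and $\tilde C$ are isomorphic over $K$. Over $|x|>\varrho$, the curve $C$ consists of two discs, while $\tilde C$ is the annulus $y^2=c(1-\varepsilon^2x)$. Galois permutes the ends of this annulus through the character $\chi_c$ of $K(\sqrt c)$. So $\tilde C$ has the same components of positive genus as $C$, and its skeleton has one more loop. Thus $\WD(\tilde J)=\WD(J)\oplus(\chi_c\otimes\St)$. It follows that
\[w(\tilde C/K)=\pm(c,-1)_K\,w(C/K),\]
with the minus sign exactly when $c$ is a square.

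Replacing $x$ by $-cx$ as a coordinate gives a monic equation of $\tilde C$, with algebra $K\times L$ and generator $(-c\varepsilon^{-2},-c\theta)$. We claim that its Kummer image $\tilde\Lambda$ projects isomorphically onto $\Lambda$. The projection is injective, and its image is generated by the norms of $-c(x-\theta)$ at the points of $\tilde C$ with $y\neq0$.

The values of $x$ with $|x|\leq\varrho$ that occur over a given field are the same for both curves. For $|x|>\varrho$ we have $x-\theta\equiv x$ modulo squares. A point of $C$ with such an $x$ is defined over a field containing $\sqrt c$. At a point of $\tilde C$ with such an $x$ we have $-c\varepsilon^2x=z^2-c$ for some $z$. In both cases the resulting class is a norm from $K(\sqrt c)$. All such norms occur for both curves, from the points over $K(\sqrt c)$ with $\varrho<|x|\leq\varrho'$. Since $-c$ is itself a norm, the claim follows.

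Now apply Theorem~\ref{odd} to $\tilde C$. The derivative at the rational root is a square, the element $h$ of \ref{deg} is $(1,h)$ modulo squares, and $R$ is multiplied by $c^4$. The difference $\theta-\tb$ is replaced by $c(\tb-\theta)$. This gives (1).

(2) The odd part of the order of the inertia image in $\WD(J)$ is the order of an element with integral characteristic polynomial of degree $2g$. So each prime power dividing it is at most $3g$. The same bound holds for the action on the $2g+2$ roots. By Abhyankar's lemma, both inertia images are $2$-groups over $K_k$, and $(*)$ holds over an unramified extension $K'/K_k$ of odd degree. The representation $\Ind_{K'}^{K_k}\1$ is the sum of $\1$ and pairs of inverse characters, so $w(C/K')=w(C/K_k)$. It remains to apply Lemma~\ref{tame} to each $K_i/K_{i-1}$.
\end{proof}

\subsection{An example}
Let $C/\Q_2$ be the curve $y^2=x^5+x$. Its Jacobian is isogenous to the product of the elliptic curves $y^2=x(x^2\pm4x+2)$. These have conductor $2^8$, and their discriminant $2^9$ is a cube. So $C$ is wildly ramified and Theorem~\ref{odd} applies.

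We have $L'=\Q_2(\zeta)$ with $\theta=\zeta$ a primitive $8$th root of unity. Take $\tb=-\zeta$, so that $M=\Q_2(i)$ and $s=1$. The Kummer image has dimension $3$. The points with $x=0$, $x=4$ and $x=i$ give the classes $\zeta$, $5\zeta$ and $\zeta\sqrt2$ in $L'^\times/L'^{\times2}$, which are independent. Their norms to $M$ generate the class of $i$, so $r=1$.

Modulo squares $h=(1,\zeta)$, and we may take $a=h$. Both $-1$ and $2$ are squares in $L'$, and $-\delta_M$ is a square in $M_2=\Q_2$. So the last three symbols are trivial, and
\[w(C/\Q_2)=(-1)^{1+1}(-1,-1)_{\Q_2}=-1 .\]
This agrees with Cremona's tables: over $\Q$ the two elliptic curves are 256a1 and 256d1, which have good reduction outside $2$ and analytic ranks $1$ and $0$.

\end{document}
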